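\documentclass[11pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\OO{\mathcal O}
\def\VV{\mathcal V}
\def\MM{\mathcal M}
\def\EE{\mathcal E}
\def\LL{\mathcal L}
\def\HH{\mathcal H}
\def\mm{\mathfrak m}
\def\eps{\varepsilon}
\def\Fi{\varphi}
\def\sm{\mathrm{sm}}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\spr}{spr}

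\begin{document}
\title[Minimal log discrepancies and the Gorenstein index]
{Minimal log discrepancies and the Gorenstein index\\ via degenerating annuli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Shokurov's index conjecture and the ascending chain condition for minimal log discrepancies in the upper half of their range, in every dimension $n$. This covers all isolated klt singularities with $\mld>\frac{n-1}{2}$ and all canonical singularities with $\mld>n-2$. We list the values that occur, and show that the value determines the index. We also prove that the index of any fourfold appearing in a minimal model program of a smooth fourfold of Picard number $\rho$ is at most $2\rho-1$ at each point. These results follow from an extension to arbitrary klt singularities of the relation between the ages of a matrix and of its inverse. To prove it, we degenerate to a cone with a $\C^*$-action and construct equivariant holomorphic annuli in the smooth locus which pinch off at the singular point.
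\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Overview of the results}

\subsection{The index and the minimal log discrepancy}
Let $x$ be a closed point of a complex klt variety $X$ of dimension $n$. Write $A_X(E)$ for the log discrepancy of a prime divisor $E$ over $X$. The {\bf minimal log discrepancy} $\mld_x(X)$ is the least value of $A_X(E)$ among the divisors with centre $x$. The {\bf index} at $x$ is the least $r\geq1$ such that $rK_X$ is Cartier at $x$, so $r=1$ means that $x$ is a Gorenstein point. Clearly $\mld_x(X)\in\frac1r\Z$. Two conjectures of Shokurov concern these numbers. In the case without boundary, they read as follows.
\begin{itemize}
\item {\bf ACC conjecture} \cite{Sho88}. For fixed $n$, there is no infinite strictly increasing sequence of minimal log discrepancies.
\item {\bf Index conjecture} (see \cite{Kwk15,NS-index}). The index is bounded in terms of $n$ and $\mld_x(X)$.
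\end{itemize}
The ACC conjecture for pairs and lower semicontinuity of minimal log discrepancies together imply termination of flips \cite{Sho04}. Proofs of lower semicontinuity, and hence of the bound $\mld_x(X)\leq n$, appear in recent preprints of Landi \cite{Lan26} and Liu \cite{Liu26}. The two conjectures above remain open.

The model result is Kawamata's theorem \cite{Kaw92}: a terminal threefold point of index $r>1$ has $\mld=1+\frac1r$. Its proof uses the classification of such points. The ACC is also known for surfaces \cite{Ale93}, terminal threefold pairs \cite{HLL}, toric singularities \cite{Bor97} and quotient singularities \cite{NS22}. The index conjecture is known for canonical threefolds \cite{Kwk15}, toric singularities \cite{Amb09} and quotient singularities \cite{NS-index}, and it fails without the klt assumption \cite{NS26}. These results rely on low dimension or on an explicit presentation of the singularity. Our first theorem needs neither.

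\begin{thm}\label{ThmIndex}
Let $x\in X$ be a klt point of dimension $n$ and index $r>1$. Let $d$ be the dimension at $x$ of the non-Gorenstein locus of $X$. If $\mld_x(X)>\frac{n+d-1}{2}$, then
$$
\mld_x(X)=\frac{n+d-1}{2}+\begin{cases} 1/r & \text{if $n+d$ is odd,}\\ 1/(2r) & \text{if $n+d$ is even,}\end{cases}
$$
and in the second case $r$ is odd.
\end{thm}

All these values occur (Example \ref{ExSharp}). The case $d=0$ gives a complete list.

\begin{cor}\label{CorIsolated}
Let $n\geq2$. The minimal log discrepancies larger than $\frac{n-1}{2}$ of $n$-dimensional klt points which are smooth or isolated singularities are exactly the following:
\begin{enumerate}
\item the integers in $(\frac{n-1}{2},n]$, for which the index is $1$;
\item for $n$ odd, the numbers $\frac{n-1}{2}+\frac1r$ with $r\geq2$, for which the index is $r$;
\item for $n$ even, the numbers $\frac{n-1}{2}+\frac1{2r}$ with $r\geq3$ odd, for which the index is $r$.
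\end{enumerate}
In particular, the ACC conjecture and the index conjecture hold in this range.
\end{cor}

For non-isolated singularities we obtain a gap theorem, and Kawamata's theorem in all dimensions.

\begin{cor}\label{CorTop}
Let $x\in X$ be a klt point of dimension $n$ and index $r>1$.
\begin{enumerate}
\item We have $\mld_x(X)\leq n-\frac43$. So klt points with $\mld\geq n-1$ are Gorenstein.
\item If $X$ is canonical and $\mld_x(X)>n-2$, then $\mld_x(X)=n-2+\frac1r$.
\end{enumerate}
\end{cor}

\subsection{The index along the minimal model program of a fourfold}
Can the singularities created by the minimal model program of a smooth variety be bounded by its topology? For threefolds, Cascini--Zhang \cite{CZ14} bounded their indices in terms of the Picard number, and deduced an effective form of finite generation. Their argument rests on the structure theory of terminal threefolds, which has no known counterpart in dimension four. We answer the question for the index of fourfolds.

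Recall that the {\bf difficulty} of a terminal variety is the number of exceptional divisors over it with log discrepancy less than $2$.

\begin{thm}\label{ThmFourfold}
At every point of a terminal fourfold $X$, the index satisfies $r\leq 2\cdot\mathrm{difficulty}(X)+1$. If $X$ is obtained from a smooth projective fourfold $Y$ by steps of a $K_Y$-minimal model program, then
$$r\leq 2(\rho(Y)-\rho(X))+1\leq 2\rho(Y)-1.$$
\end{thm}

\begin{cor}\label{CorRing}
The canonical ring of a smooth projective fourfold of general type is generated in degrees bounded by a function of its Picard number alone.
\end{cor}

\subsection{The age inequality}
A matrix $g$ of finite order with eigenvalues $e^{2\pi i\theta_j}$, $0\leq\theta_j<1$, has $\age(g)=\sum\theta_j$. Ages compute log discrepancies of quotient singularities \cite{Rei87}, and they satisfy
\begin{equation}\label{EqLinear}
\age(g)+\age(g^{-1})=\operatorname{codim}\Fix(g).
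\end{equation}
Our main theorem is a substitute for \eqref{EqLinear} when $g$ acts on a singular variety. A {\bf divisorial valuation} will mean $\nu=m\cdot\ord_E$ for an integer $m\geq1$, and we put $A_X(\nu)=mA_X(E)$. A {\bf quasi-\'etale cover} is a finite surjection of normal varieties which is \'etale in codimension one.

\begin{thm}\label{ThmAge}
Let $\pi:V\to X$ be a quasi-\'etale cover of $n$-dimensional klt varieties, with $K_V$ Cartier. Let $g$ be an automorphism of $V$ with $\pi\circ g=\pi$. Let $v\in\Fix(g)$, and suppose that $g^*$ acts on the fibre of $\omega_V$ at $v$ by $e^{2\pi i\chi}$. Let $Z\neq V$ be a closed subset of $\Fix(g)$ containing $v$, which near $v$ is the zero set in $\Fix(g)$ of $k$ regular functions.

Then there are divisorial valuations $\nu_+,\nu_-$ over $X$, with centres contained in $\pi(Z)$, such that
$$
A_X(\nu_\pm)\equiv\pm\chi \pmod{\Z}\qquad\text{and}\qquad A_X(\nu_+)+A_X(\nu_-)\leq n+k.
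$$
\end{thm}

We use two cases: $Z=\Fix(g)$ with $k=0$, and $Z=\{v\}$ with $k=\dim_v\Fix(g)$. For $g=\mathrm{id}$ the latter recovers the bound $\mld\leq n$. It also gives a purity theorem.

\begin{cor}\label{CorPurity}
If a quasi-\'etale cover of an $n$-dimensional klt variety $X$ is branched at $x$, then its branch locus has dimension at least $2\mld_x(X)-n$ at $x$. In particular, an isolated klt singularity with $n\geq2$ and $\mld>\frac n2$ has simply connected link.
\end{cor}

\subsection{Degenerating annuli}
The curves $ab=q$ in a bidisc are annuli for $q\neq0$, and they degenerate to two discs meeting at a node. The rotations $(a,b)\mapsto(\zeta a,\zeta^{-1}b)$ preserve each curve and turn the two discs in opposite directions. The geometric input for Theorem \ref{ThmAge} is that this picture can be realised in any klt singularity.

\begin{thm}\label{ThmNode}
Let $g$ be an automorphism of finite order of a klt variety $V$, fixing a point $v$. Then for some $N\geq1$ there is a holomorphic germ $\Fi:(\C^2,0)\to(V,v)$ such that
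$$
\Fi(e^{2\pi i/N}a,\,e^{-2\pi i/N}b)=g\,\Fi(a,b),\qquad \Fi(a,b)\in V^{\sm}\ \text{ for }(a,b)\neq0.
$$
\end{thm}

The annuli $\Fi|_{\{ab=q\}}$ lie in the smooth locus, so the dimension of their moduli space is at least the expected one. Pinching the annulus is a single condition, $q=0$. So the two limiting discs also move in a large family. Log discrepancies measure the codimension of families of discs, and Theorem \ref{ThmAge} follows by comparing the two counts.

Several ideas here come from earlier work. The relation between log discrepancies and codimensions of families of arcs is due to Ein--Musta\c{t}\u{a}--Yasuda \cite{EMY03} and Ein--Lazarsfeld--Musta\c{t}\u{a} \cite{ELM04}. McLean \cite{McL16} related discrepancies to indices of Reeb orbits. The closest predecessor of our argument is the work of Li--Zhou \cite{LZ25}, who used rational orbifold curves to prove $\mld\leq n$ for isolated Fano cone singularities. Our equivariant nodes are the balanced nodes of Abramovich--Vistoli \cite{AV02}. Moving holomorphic arcs off the singular locus was studied by Johnson--Koll\'ar \cite{JK13} and Koll\'ar--N\'emethi \cite{KN15}, and our finite-dimensional moduli space is in the spirit of Drinfeld's model of arc spaces \cite{Dri02}.

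\begin{rmk}[Scope of the results]
We do not prove the ACC conjecture or the index conjecture below the threshold of Theorem \ref{ThmIndex}, nor for pairs. The proofs use one recent result, which is so far available in preprint form: the existence of free rational curves in the smooth locus of a klt Fano variety, due to Z.~Xu \cite{Xu26} and to Chen--Tseng \cite{CT26} (Theorem \ref{ThmFree}). Lower semicontinuity of minimal log discrepancies is not used.
\end{rmk}

\section{Klt singularities with an automorphism}

\subsection{Log discrepancies}
We work over $\C$ and follow the terminology of \cite{KM98}. We use two standard facts.
\begin{enumerate}
\item[(F1)] For a quasi-\'etale cover $V\to X$, the variety $V$ is klt if and only if $X$ is. A divisorial valuation over $V$ restricts to a divisorial valuation over $X$ with the same log discrepancy (see \cite[Prop.5.20]{KM98} and its proof).
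\item[(F2)] Let $Y\to X$ be a resolution and let $D_1,\dots,D_s$ be components of a simple normal crossings divisor on $Y$ which contains the exceptional locus. The monomial valuation with integer weights $m_j>0$ along a component of $\bigcap D_j$ is divisorial, and has log discrepancy $\sum m_jA_X(D_j)$.
\end{enumerate}

\subsection{Degeneration to a cone. Free rational curves}\label{SubsecCone}
The first result we quote is the existence of Koll\'ar components \cite[Lem.1]{Xu14}. One applies it to the quotient by $g$ with its branch divisor, and pulls back. For that step, and for the properties of the associated cone, see \cite[Sec.2]{LX20} and \cite{Kol04}.

\begin{thm}\label{ThmKollar}
Let $V=\Spec R$ be klt of dimension $n\geq2$, and let $g$ be an automorphism of finite order fixing $v$. There is a $g$-invariant prime divisor $S$ over $V$ with centre $v$ such that, for $\mathfrak a_k:=\{h\in R:\ord_Sh\geq k\}$:
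\begin{enumerate}
\item the algebra $\mathcal R:=\bigoplus_{k\in\Z}\mathfrak a_kt^{-k}\subset R[t,t^{-1}]$ is finitely generated;
\item $V_0:=\Spec\bigoplus_{k\geq0}\mathfrak a_k/\mathfrak a_{k+1}$ is a klt variety, and some positive multiple of $K_{V_0}$ has a homogeneous generator of positive degree;
\item $S=\operatorname{Proj}\bigoplus_{k\geq0}\mathfrak a_k/\mathfrak a_{k+1}$ underlies a klt log Fano pair.
\end{enumerate}
\end{thm}

Put $\VV:=\Spec\mathcal R$. It carries commuting actions of $g$ and $\C^*$, where $\mathfrak a_kt^{-k}$ has degree $k$. The function $t:\VV\to\C$ is flat and $g$-invariant, has degree $-1$, and has central fibre $V_0$. The inclusion $R\subset\mathcal R$ defines a map
$$\pr:\VV\to V$$
which is $\C^*$-invariant and $g$-equivariant. It contracts $V_0$ to $v$, and $(\pr,t)$ identifies $\{t\neq0\}$ with $V\times\C^*$.

\begin{thm}[{\cite[Thm.1.1]{Xu26}, \cite[Cor.6.2]{CT26}}]\label{ThmFree}
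Let $F$ be a projective klt variety of positive dimension with $-K_F$ ample. Then there is a non-constant map $f:\PP^1\to F^{\sm}$ which is free, meaning that $f^*T_F$ is nef.
\end{thm}

\subsection{Sprays and nodes}
Let $V$ be a normal affine variety with an automorphism $g$ of finite order fixing $v$. Choose regular vector fields $\theta_1,\dots,\theta_s$ on $V$ which are eigenvectors for $g$ and span the tangent space at every smooth point. The time-one flows define a holomorphic map
$$\spr(y,c):=\exp\big(\textstyle\sum c_i\theta_i\big)(y)\qquad\text{for }(y,c)\in V\times\C^s\text{ near }(v,0),$$
which we call a {\bf spray}. It is equivariant for a diagonal action of $g$ on $\C^s$. Each $\spr(\cdot,c)$ is a local biholomorphism, so it preserves $V^{\sm}$. For $y\in V^{\sm}$, the map $\spr(y,\cdot)$ is a submersion at $c=0$.

Given $N$ with $g^N=\mathrm{id}$, put $\zeta=e^{2\pi i/N}$ and let $g$ act on $\C^2$ by $(a,b)\mapsto(\zeta a,\zeta^{-1}b)$. We call $N$ the {\bf level}. A function $h$ has {\bf weight} $j$ if $h\circ g=\zeta^jh$.

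\begin{de}
A holomorphic germ $f:(\C,0)\to V$ is {\bf displaceable} if there is a holomorphic germ $F:(\C^2,0)\to V$ with $F(u,0)=f(u)$ and $F(u,\eps)\in V^{\sm}$ for $\eps\neq0$.

An equivariant holomorphic germ $\Fi:(\C^2,0)\to(V,v)$ is a {\bf node} if it maps the complement of the origin into $V^{\sm}$. It is a {\bf weak node} if it maps the two punctured axes into $V^{\sm}$, and its restriction to each curve $ab=q\neq0$ is displaceable at every point.
\end{de}

Theorem \ref{ThmNode} says that nodes exist when $V$ is klt. Precomposing a node with $(a,b)\mapsto(a^k,b^k)$ multiplies its level by $k$.

\begin{lm}\label{LemGeneral}
Let $B\subsetneq V$ be a closed algebraic subset. If there is a node (respectively a weak node), then there is one of the same level which maps neither axis into $B$.
\end{lm}
\begin{proof}
Let $j_i\in\{1,\dots,N\}$ be the weight of the coordinate $c_i$ of a spray. Replace $\Fi$ by $\spr(\Fi,c)$, where $c_i=\eps_i(a^{j_i}+b^{2N-j_i})$. This is again a node or a weak node: in the second case, apply the same flows to the displacing families. Fix a small non-zero point on each axis. The value of the new map at either point is a submersive function of $(\eps_i)$ at $0$. So a general small choice of $(\eps_i)$ sends both points outside $B$.
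\end{proof}

\section{Displacing arcs off the singular locus}\label{SecDisplace}

\subsection{Overview}
We keep the notation of Section \ref{SubsecCone}. We will show that, for a suitable $m$, a general arc with contact order $m$ along $S$ is displaceable. The displacing family is first found in the cone $V_0$, as the cone over a rational curve, and is then deformed to $V$.

\subsection{Rational curves on the cone}
Call a morphism $\kappa:\C^2\setminus0\to V_0^{\sm}$ {\bf homogeneous of degree $m$} if $\kappa(\lambda y)=\lambda^m\cdot\kappa(y)$ for $\lambda\in\C^*$. The $\C^*$-invariant sections of $\kappa^*T_{V_0}$ then form a vector bundle $\EE_\kappa$ on $\PP^1$.

\begin{lm}\label{LemCone}
There are an integer $m\geq1$ and a dense Zariski open set $U\subset V_0^{\sm}$ such that every $z\in U$ equals $\kappa(1,0)$ for some homogeneous $\kappa$ of degree $m$ with $\EE_\kappa$ nef.
\end{lm}
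\begin{proof}
Let $o\in V_0$ be the vertex and let $F=\big((V_0\times\C)\setminus(o,0)\big)/\C^*$, where the factor $\C$ has degree $1$. The action on $V_0$ is effective, as $\ord_S$ has value group $\Z$. So the action on $V_0\times\C$ is free outside a subset of codimension two, and the slices for the action are local quasi-\'etale covers of $F$. By (F1) and Theorem \ref{ThmKollar}(2), $F$ is klt and $-K_F$ is ample. By purity of the branch locus, the quotient map is a principal $\C^*$-bundle over $F^{\sm}$.

Theorem \ref{ThmFree} gives a free curve $f:\PP^1\to F^{\sm}$. Let $m>0$ be its degree with respect to $\OO_F(1)$. It lifts to a map $\C^2\setminus0\to V_0^{\sm}\times\C$ which is homogeneous of degree $m$. Let $\kappa$ be the first component. The Euler sequence
$$0\to\OO\to\EE_\kappa\oplus\OO(m)\to f^*T_F\to0$$
shows that $\EE_\kappa$ is nef. As $f$ varies among its free deformations, the points $f([1:0])$ cover a dense open subset of $F^{\sm}$. Let $U$ be its intersection with the chart $V_0\times\{1\}\subset F$, and rescale each lift so that it sends $(1,0)$ into this chart.
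\end{proof}

\subsection{Deforming from the cone to $V$}
\begin{prop}\label{PropDisplace}
Let $f:(\C,0)\to\VV$ be a holomorphic germ with $f(0)\in U$, such that $t\circ f$ vanishes to order exactly $m$. Then $\pr\circ f$ is displaceable.
\end{prop}
\begin{proof}
Choose the coordinate $u$ so that $t\circ f=u^m$, and take $\kappa$ from Lemma \ref{LemCone} with $\kappa(1,0)=f(0)$. Let $\VV^\circ\subset\VV$ be the open set on which $t$ is a smooth morphism. Its central fibre is $V_0^{\sm}$ and its other fibres are $V^{\sm}$. Let $\C^*$ act on
$$T_k:=(\C^2\setminus0)\times\Spec\C[\tau]/(\tau^{k+1})$$
by $\lambda\cdot(u,\eps,\tau)=(\lambda u,\lambda\eps,\lambda^{-1}\tau)$. We construct compatible morphisms $\kappa_k:T_k\to\VV^\circ$ with $\kappa_0=\kappa$ and
\begin{equation}\label{EqKappa}
\kappa_k(\lambda\cdot y)=\lambda^m\cdot\kappa_k(y),\qquad t\circ\kappa_k=\tau^m,\qquad \kappa_k(u,0,\tau)=u^m\cdot f(u\tau).
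\end{equation}
The last condition is consistent with the other two, because $t$ has degree $-1$.

Suppose $\kappa_{k-1}$ is given. Over each standard affine chart of $\PP^1$, an equivariant map is determined by its restriction to the slice $u=1$ or $\eps=1$. So smoothness of $t$ provides local extensions satisfying \eqref{EqKappa}. Two such extensions differ by an invariant section of $\tau^k\eps\cdot\kappa^*T_{V_0}$, that is, by a section of $\EE_\kappa(k-1)$. Since $\EE_\kappa$ is nef, $H^1(\PP^1,\EE_\kappa(k-1))=0$. Hence $\kappa_k$ exists.

A function $h\in R$ is $\C^*$-invariant on $\VV$. So its pull-back under the $\kappa_k$ is a series $\sum_j\tau^jh_{(j)}(u,\eps)$, where $h_{(j)}$ is a homogeneous polynomial of degree $j$. The ring homomorphism
$$R\to\C[[u,\eps]],\qquad h\mapsto\textstyle\sum_jh_{(j)}$$
is a formal map $\widehat F$ to $V$. By \eqref{EqKappa}, $\widehat F(u,0)=\pr f(u)$.

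The complement of $\VV^\circ$ is the zero set of finitely many homogeneous elements $h_it^{-k_i}\in\mathcal R$, and each $h_i\in R$ vanishes on $\Sing V$. Those with $k_i<0$ vanish on $V_0$, and we discard them. For the others, $t\circ\kappa_k=\tau^m$ gives
$$h_i\circ\widehat F=(h_it^{-k_i})\circ\kappa+(\text{terms of degree}>mk_i).$$
The forms $(h_it^{-k_i})\circ\kappa$ have no common zero on $\C^2\setminus0$.

Embed $V$ in an affine space and write $\widehat F=\pr f(u)+\eps\widehat G(u,\eps)$. Artin's approximation theorem \cite{Art68} says that a formal solution of a system of analytic equations agrees, to any given order, with a convergent solution. Applied to $\widehat G$, it gives a holomorphic germ $F:(\C^2,0)\to V$ with $F(u,0)=\pr f(u)$, such that $h_i\circ F$ and $h_i\circ\widehat F$ agree in degrees $\leq mk_i$. The $h_i\circ F$ therefore have no common zero in a punctured neighbourhood of the origin. So $F$ maps that neighbourhood into $V^{\sm}$.
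\end{proof}

\section{The moduli space of annuli}\label{SecModuli}

\subsection{Overview}
Maps from annuli to $V$ form an infinite-dimensional space. To obtain a finite-dimensional one, we fix a generically \'etale map $x:V\to\C^n$ and only allow polynomial changes of the composite with $x$. The resulting space $\MM$ is used twice: in this section to turn weak nodes into nodes, and in Section \ref{SecCount} for the dimension count.

\subsection{Lifting along a generically \'etale map}\label{SubsecLift}
Let $V$ be a normal affine variety of dimension $n$, with $g$ and $v$ as before. Choose $g$-eigenfunctions $x_1,\dots,x_n$ such that $x=(x_1,\dots,x_n)$ is generically \'etale. Let $\partial_i$ be the rational vector fields dual to the $dx_i$. Let $B\subsetneq V$ be any closed subset outside of which $V$ is smooth and $x$ is \'etale. Choose a non-zero $g$-invariant function $\delta_0$ vanishing on $B$ such that all $\delta_0\partial_i$ are regular, and put $\delta:=\delta_0^2$.

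\begin{lm}\label{LemSigma}
There is a holomorphic map $\sigma$ from a neighbourhood of $(v,0)\in V\times\C^n$ to $V$ such that
$$\sigma(y,0)=y,\qquad x(\sigma(y,\eta))=x(y)+\delta(y)\,\eta,\qquad \sigma(y,\eta)\in V^{\sm}\ \text{ for }y\in V^{\sm}.$$
\end{lm}
\begin{proof}
We have $\delta\partial_i(\delta)=\delta h_i$ for the regular functions $h_i=2\delta_0\partial_i(\delta_0)$. Let $y_s$ be the flow line of $\sum c_i\delta\partial_i$ starting at $y$. Then $\delta(y_s)=\delta(y)\exp\int_0^s\sum c_ih_i(y_{s'})\,ds'$. Hence
$$x(y_1)-x(y)=c\int_0^1\delta(y_s)\,ds=\delta(y)\,\Psi(y,c),$$
where $\Psi$ is holomorphic and $\Psi(y,c)=c+O(|c|^2)$. Solve $\Psi(y,c)=\eta$ for $c$, and put $\sigma(y,\eta)=y_1$.
\end{proof}

\subsection{Construction of $\MM$}\label{SubsecM}
Let $\Fi$ be a weak node of level $N$ such that $\delta\circ\Fi$ vanishes identically on neither axis. After rescaling $(a,b)$, we may assume that $\Fi$ is defined near the closed unit bidisc, that its image lies in the region where $\sigma$ is defined, and that $\delta\circ\Fi$ has no zeros on the punctured axes. Put
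$$C_q:=\{ab=q,\ |a|\leq1,\ |b|\leq1\}.$$
For small $q$, the function $\delta\circ\Fi$ has no zeros on the two {\bf collars} $|a|\geq\frac12$ and $|b|\geq\frac12$ of $C_q$.

Let $k_i^\pm\in\{0,\dots,N-1\}$ be congruent to $\pm(\text{weight of }x_i)$, and let $n_0$ be the number of $x_i$ of weight zero. Thus
\begin{equation}\label{EqWeights}
\textstyle\frac1N\sum_i(k_i^++k_i^-)=n-n_0.
\end{equation}
Fix an integer $\ell\geq1$. Let $P^+$ be the space of $n$-tuples whose $i$-th entry is $a^{k_i^+}$ times a polynomial of degree $<\ell$ in $a^N$. Define $P^-$ in the same way using $b$ and $k_i^-$. Let
$$P:=\{(p^+,p^-)\in P^+\oplus P^-:\ p^+(0)=p^-(0)\},\qquad \dim P=2n\ell-n_0.$$
We view $p\in P$ as the equivariant map $p^+(a)+p^-(b)-p^+(0)$ from $\C^2$ to $\C^n$.

Let $(q,p)$ lie in a small ball in $\C\times P$. On each collar of $C_q$ there is a unique map $w$ to $V$, close to $\Fi$, with
\begin{equation}\label{EqLift}
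x\circ w=x\circ\Fi+p.
\end{equation}
It is equivariant, and it depends holomorphically on $(q,p)$.

\begin{de}
Let $\MM$ be the set of $(q,p)$ in this ball for which the maps on the two collars extend to a holomorphic map $w_{q,p}:C_q\to V$. Let $\MM^\circ\subset\MM$ be the subset where $q\neq0$ and $w_{q,p}(C_q)\subset V^{\sm}$.
\end{de}

The extension is equivariant and satisfies \eqref{EqLift}, by the identity theorem. Note that $(q,0)\in\MM$, with $w_{q,0}=\Fi|_{C_q}$.

\begin{lm}\label{LemAnalytic}
Both $\MM$ and $\MM\setminus\MM^\circ$ are analytic subsets of the ball, and $w_{q,p}(a,b)$ is holomorphic in all its variables.
\end{lm}
\begin{proof}
Embed $V$ in an affine space, and let $\sum\alpha_ja^j$ and $\sum\beta_jb^j$ be the Laurent series of $w$ on the collars. Their coefficients are holomorphic in $(q,p)$. An extension exists if and only if
$$\alpha_{-j}=q^j\beta_j\quad\text{and}\quad\beta_{-j}=q^j\alpha_j\qquad\text{for all }j\geq0.$$
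It is then given by $\sum_{j\geq0}\alpha_ja^j+\sum_{j>0}\beta_jb^j$, and it lands in $V$ by the identity theorem. In the family of curves over $\MM$, the preimage of $\Sing V$ is an analytic subset which avoids the collars. So it is proper over $\MM$, and its image is analytic.
\end{proof}

\subsection{From weak nodes to nodes}
\begin{prop}\label{PropWeak}
If there is a weak node, then there is a node.
\end{prop}
\begin{proof}
By Lemma \ref{LemGeneral} we may assume that $\Fi$ is as in Section \ref{SubsecM}. By the argument principle, the number of zeros of $\delta\circ\Fi$ on $C_q$, counted with multiplicity, is independent of small $q\neq0$. Take $\ell$ larger than this number. We claim that $(q,0)$ lies in the closure of $\MM^\circ$ for all small $q\neq0$.

Write $w=\Fi|_{C_q}$. The group $\Z/N$ acts freely on $C_q$, and $u=a^N$ is a coordinate on the quotient. Choose one point in each orbit of zeros of $\delta\circ w$, and small closed discs $\Delta_j$ around these points, whose translates are all disjoint. As $\Fi$ is a weak node, there are holomorphic families $f_{j,\eps}:\Delta_j\to V$ with $f_{j,0}=w$ and $f_{j,\eps}(\Delta_j)\subset V^{\sm}$ for $\eps\neq0$.

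For small $\eps$, the zeros of the functions $\delta\circ f_{j,\eps}$ form a divisor of constant degree, less than $\ell$, on the $u$-line. Hermite interpolation gives $p_\eps\in P^+$ such that
$$\eta_{j,\eps}:=\frac{x\circ w+p_\eps-x\circ f_{j,\eps}}{\delta\circ f_{j,\eps}}\quad\text{is holomorphic on }\Delta_j\text{ for every }j.$$
We view $p_\eps$ as an element of $P$ with constant $p^-$. Hermite's contour integral formula shows that $p_\eps\to0$ as $\eps\to0$. By the maximum principle, $\eta_{j,\eps}\to0$ uniformly.

By Lemma \ref{LemSigma}, the map $\sigma(f_{j,\eps},\eta_{j,\eps})$ is a lift of $x\circ w+p_\eps$ over $\Delta_j$. It is close to $w$, and it lands in $V^{\sm}$ for $\eps\neq0$. Extend it equivariantly to the translates of $\Delta_j$. On the rest of $C_q$, the map $x$ is \'etale along $w$, so there is a unique lift close to $w$. By uniqueness these lifts agree near the boundaries of the discs. Thus $(q,p_\eps)\in\MM^\circ$, which proves the claim.

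It follows that the origin lies in the closure of $\MM^\circ$. By Lemma \ref{LemAnalytic} there is a holomorphic arc $s\mapsto(q(s),p(s))$ in $\MM$ which starts at the origin and lies in $\MM^\circ$ for $s\neq0$. Reparametrise it so that $q(s)=s^k$. Then
$$(a,b)\mapsto w_{q(ab),\,p(ab)}(a^k,b^k)$$
is equivariant of level $kN$. It lands in $V^{\sm}$ for $ab\neq0$, and it equals $\Fi(a^k,b^k)$ for $ab=0$. So it is a node.
\end{proof}

\section{Existence of nodes}

\subsection{Overview}
We prove Theorem \ref{ThmNode} by induction on the dimension. A $g$-invariant ray of the cone $V_0$ has a transversal slice of dimension $n-1$, so it carries a node by induction. We push that node off the central fibre of $\VV$ and project it to $V$. The result passes through $v$ along a curve. We arrange that it does so with contact order $m$, so that Proposition \ref{PropDisplace} makes it a weak node.

\subsection{Proof of Theorem \ref{ThmNode}}
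If $v$ is a smooth point, the constant map is a node. This covers $n\leq1$. Assume that $n\geq2$ and that $V$ is affine. We use the notation of Section \ref{SubsecCone}, and we take $m$ and $U$ from Lemma \ref{LemCone}.

\smallskip
{\bf Step 1: a node in the cone.}
The variety $S$ has rational singularities and $H^i(S,\OO_S)=0$ for $i>0$, by Theorem \ref{ThmKollar}(3) and Kawamata--Viehweg vanishing. The holomorphic Lefschetz formula on an equivariant resolution shows that $g$ has a fixed point on $S$. So there are $z\in V_0\setminus\{o\}$ and $\lambda\in\C^*$ such that the automorphism $g':=\lambda\cdot g$ of $\VV$ fixes $z$. The stabiliser of $z$ in $\C^*$ is finite, so $\lambda$ is a root of unity and $g'$ has finite order. We have $\pr\circ g'=g\circ\pr$ and $t\circ g'=\lambda^{-1}t$.

Choose a $g'$-eigenfunction $h$ on $V_0$, homogeneous of positive degree, with $h(z)=1$. It is necessarily $g'$-invariant. The action map $\C^*\times\{h=1\}\to V_0$ is \'etale. So the component of $\{h=1\}$ through $z$ is a $g'$-invariant klt variety of dimension $n-1$, whose smooth locus lies in $V_0^{\sm}$. By induction there is a node $\Fi_0:(\C^2,0)\to(V_0,z)$ for $g'$.

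Raise its level to a multiple of the order of $g'$ on $\VV$, and then multiply the level by $m$. For the resulting level $N$, the function $t$ has weight $mj$ for some $0\leq j<N$. Choose $\beta\in\mathcal R$ which vanishes on $V_0\setminus U$ but not on all of $V_0$. By Lemma \ref{LemGeneral}, applied to $V_0$, we may assume that $\beta\circ\Fi_0\neq0$. Let $s$ be its order of vanishing at the origin.

\smallskip
{\bf Step 2: leaving the central fibre.}
For a large integer $k$, put
$$\psi:=a^{M}+b^{M'},\qquad M=kN+j,\quad M'=(k+2)N-j.$$
This function has weight $j$, so $\psi^m$ has the same weight as $t$. Let $\mm\subset\C\{a,b\}$ be the maximal ideal. Take a spray for $(\VV,z,g')$. We claim that there is an equivariant germ $c(a,b)$, with entries in $\mm^{s+1}$, such that
\begin{equation}\label{EqPush}
\Fi_1:=\spr(\Fi_0,c)\quad\text{satisfies}\quad t\circ\Fi_1=\psi^m.
\end{equation}
This is Tougeron's implicit function theorem \cite{Tou72}. We recall the argument in order to check equivariance. By Taylor's formula,
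$$t\big(\spr(\Fi_0(a,b),c)\big)=\textstyle\sum_i l_i(a,b)\,c_i+\sum_{i,i'}Q_{ii'}(a,b,c)\,c_ic_{i'},$$
where we may take every summand to have the weight of $t$. The function $t$ is a submersion along $V_0^{\sm}$, so the $l_i$ have no common zero outside the origin. Thus they generate an ideal containing a power of $\mm$. For large $k$ we can therefore write $\psi^m=\sum\Gamma_{ii'}l_il_{i'}$ with $\Gamma_{ii'}\in\mm^{s+1}$, again with every summand of the weight of $t$. Substituting $c=\Theta l$ for a square matrix $\Theta$, it suffices to solve
$$\Theta+\Theta^{\mathsf T}Q(a,b,\Theta l)\,\Theta=\Gamma.$$
The ordinary implicit function theorem gives a unique solution with $\Theta(0)=0$. Its entries lie in $\mm^{s+1}$, and uniqueness makes $c=\Theta l$ equivariant. This proves \eqref{EqPush}.

\smallskip
{\bf Step 3: the projection is a weak node.}
The germ $\Fi:=\pr\circ\Fi_1:(\C^2,0)\to(V,v)$ is equivariant for $g$. Since $V_0^{\sm}\subset\VV^{\sm}$, the map $\Fi_1$ sends the complement of the origin into $\VV^{\sm}$. So $\Fi$ lands in $V^{\sm}$ wherever $\psi\neq0$. This includes the punctured axes.

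It remains to consider the curve $\psi=0$. As $\gcd(M,M')\leq M'-M\leq2N$, each of its branches has multiplicity $M/\gcd(M,M')\geq k/2$. On the other hand $\beta\circ\Fi_1\equiv\beta\circ\Fi_0$ modulo $\mm^{s+1}$, so $\beta\circ\Fi_1$ has order $s$. For $k>2s$ it cannot vanish identically on any branch. Hence $\Fi_1$ maps the non-zero points of $\{\psi=0\}$ near the origin into $U$.

On the curve $ab=q\neq0$, the function $\psi=a^M+q^{M'}a^{-M'}$ has only simple zeros. So $t\circ\Fi_1$ vanishes there to order exactly $m$. By Proposition \ref{PropDisplace}, $\Fi$ is a weak node. Proposition \ref{PropWeak} now gives a node. \qed

\section{The dimension count}\label{SecCount}

\subsection{Set-up}
We now prove Theorem \ref{ThmAge}. By (F1) we may replace $X$ by $V/\langle g\rangle$. After shrinking, $V$ is affine, $Z$ is cut out in $\Fix(g)$ by $k$ functions, and $\omega_V$ has a generator $\Omega$ with $g^*\Omega=e^{2\pi i\chi}\Omega$. Put $\Sigma:=\Sing X\cup\pi(Z)$. By purity, $\pi$ is \'etale over $X\setminus\Sigma$.

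Choose a resolution $Y\to X$ which is the blow-up of an ideal $\mathfrak b$ with zero set $\Sigma$, such that the preimage of $\Sigma$ is a simple normal crossings divisor $D=\sum D_j$, and the preimage of $\pi(Z)$ is a union of components of $D$.

In Section \ref{SubsecLift}, take $B\supset\pi^{-1}(\Sigma)$. Define the regular function $J$ on $V$ by
$$dx_1\wedge\dots\wedge dx_n=J\,\Omega.$$
It has weight $\sum k_i^+-N\chi$, and its zeros lie in $B$. By Theorem \ref{ThmNode} and Lemma \ref{LemGeneral}, there is a node $\Fi$ as in Section \ref{SubsecM}. Let $e_+$ and $e_-$ be the orders of vanishing of $J\circ\Fi(a,0)$ and $J\circ\Fi(0,b)$ at the origin. We form $\MM$ using an integer
\begin{equation}\label{EqEll}
\ell>L:=n_0+k+\frac{e_++e_-}{N}.
\end{equation}
As $\Fi$ is a node, $(q,0)\in\MM^\circ$ for $q\neq0$. By Lemma \ref{LemAnalytic}, the germ $(\MM,0)$ has an irreducible component $\MM_1$ in which $\MM_1\cap\MM^\circ$ is dense.

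\subsection{The lower bound}
\begin{lm}\label{LemLower}
$\dim\MM_1\geq1+\dim P-(e_++e_-)/N$.
\end{lm}
\begin{proof}
Choose a point of $\MM_1\cap\MM^\circ$ which lies on no other component, and let $w:C_q\to V^{\sm}$ be the corresponding map. By the argument principle, $J\circ w$ has $e_++e_-$ zeros, counted with multiplicity. They form free orbits.

Consider a zero of order $e$. Let $\Delta$ be a small closed disc around it in the coordinate $a$, containing no other zero, such that $w(\Delta)$ lies in a chart of $V^{\sm}$. Work in the Banach space of continuous maps $\Delta\to\C^n$ which are holomorphic in the interior. The derivative at $w$ of the map $w'\mapsto x\circ w'$ is multiplication by a matrix whose determinant is a unit times $J\circ w$. So it is injective, with closed image of codimension $e$. Hence this map embeds a neighbourhood of $w$ as a submanifold of codimension $e$.

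Thus, for nearby parameters $(q',p')$, the map $x\circ\Fi+p'$ has a lift over $\Delta$ close to $w$ as soon as $e$ holomorphic equations hold. Impose these equations for one zero in each orbit. The local lifts and their translates glue with the unique nearby lift over the region where $x$ is \'etale along $w$. So near the chosen point, $\MM$ contains the zero set of $(e_++e_-)/N$ holomorphic functions vanishing at that point.
\end{proof}

For $q=0$, the point $w_{0,p}(0,0)$ lies in $\Fix(g)$ by equivariance. So it takes $k$ further equations to put it in $Z$. Let $W$ be an irreducible component of the germ
$$\{(q,p)\in\MM_1:\ q=0,\ w_{0,p}(0,0)\in Z\}.$$
By Lemma \ref{LemLower} and Krull's principal ideal theorem,
\begin{equation}\label{EqLower}
\dim W\geq2n\ell-L.
\end{equation}

\subsection{The upper bound}
\begin{lm}\label{LemUpper}
There are divisorial valuations $\nu_\pm$ over $X$ with centres in $\pi(Z)$ and with $A_X(\nu_\pm)\equiv\pm\chi$ modulo $\Z$, such that the numbers
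$$\lambda_\pm:=A_X(\nu_\pm)+\frac{e_\pm-\sum_ik_i^\pm}{N}$$
are non-negative and $\dim W\leq2n\ell-\min(\lambda_+,\ell)-\min(\lambda_-,\ell)$.
\end{lm}
\begin{proof}
We show that, at a general point of $W$, the image of the tangent space $TW\subset P^+\oplus P^-$ in $P^+$ has codimension at least $\min(\lambda_+,\ell)$. The same argument applies to $P^-$, with $g^{-1}$ in place of $g$.

\smallskip
{\bf Step 1: the valuation.}
For $p\in W$ let $f_p(a):=w_{0,p}(a,0)$. The map $\pi\circ f_p$ is holomorphic in $u=a^N$, and sends the collar outside $\Sigma$. So it lifts to a disc $\gamma_p(u)$ in $Y$.

Replace $W$ by its smooth locus. The pull-back of $\mathfrak b$ to $W\times(u\text{-disc})$ has a zero set which is finite over $W$, and it is invertible outside a subset of codimension two. So, after replacing $W$ by a small open set around a general point, the following holds. The lift $\gamma_p(u)$ is holomorphic in $(p,u)$. The points of $\gamma_p^{-1}(D)$ are $u_0=0$ and $u_1(p),\dots,u_s(p)$, which are distinct and holomorphic in $p$. The contact orders $m_{\alpha j}$ of $\gamma_p$ with $D_j$ at $u_\alpha$ are constant. Put
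$$A_\alpha:=\textstyle\sum_jm_{\alpha j}A_X(D_j)>0.$$
By (F2), $A_0=A_X(\nu_+)$ for a divisorial valuation $\nu_+$. Its centre lies in $\pi(Z)$, because $\gamma_p(0)$ lies on a component of the preimage of $\pi(Z)$.

\smallskip
{\bf Step 2: a colength computation.}
Fix $p$, and drop it from the notation. Let $\HH$ be the sheaf on the $u$-disc of equivariant holomorphic $\C^n$-valued functions of $a$. It is free of rank $n$, its $i$-th generator being $a^{k_i^+}$ in the $i$-th entry. The space $P^+$ consists of the sections of $\HH$ whose coefficients are polynomials of degree $<\ell$.

Let $\LL:=\gamma^*T_Y(-\log D)$. Away from the points $u_\alpha$, the map $\pi$ identifies the tangent spaces of $Y$ and $V$, so $dx$ defines a map $\LL\to\HH$ there. This map extends over the $u_\alpha$. Indeed, take local coordinates $y_j$ on $Y$ adapted to $D$. Each $x_i$ is a bounded multivalued function on $Y$, unramified outside $D$, with monodromy of order dividing $N$. So it is holomorphic in the $N$-th roots of the equations of the $D_j$ and in the remaining coordinates. Logarithmic vector fields preserve such functions.

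We thus regard $\LL$ as a subsheaf of $\HH$. The value of $\Omega$ on a frame of $T_Y(-\log D)$ is a unit times $\prod y_j^{A_X(D_j)}$. Taking the determinant of $dx$, the length of $\HH/\LL$ is
\begin{align*}
&A_0+\tfrac1N\big(\ord_{a=0}(J\circ f)-\textstyle\sum k_i^+\big)&&\text{at }u=0,\\
&A_\alpha+\ord(J\circ f)&&\text{at }u_\alpha,\ \alpha\geq1,\\
&\ord(J\circ f)&&\text{at any other point.}
\end{align*}
These are non-negative integers. The first line shows that $\lambda_+\geq0$, since $J\circ f$ has $e_+$ zeros on the $a$-disc. It also shows that $A_0\equiv\chi$ modulo $\Z$, since $J$ has weight $\sum k_i^+-N\chi$. The second line shows that the positive numbers $A_1,\dots,A_s$ are integers. Summing over all points,
$$\operatorname{length}(\HH/\LL)=\lambda_++A_1+\dots+A_s\geq\lambda_++s.$$

\smallskip
{\bf Step 3: tangent vectors.}
Let $\LL':=\LL+\OO\cdot u\,\frac{d\gamma}{du}$. This is also a subsheaf of $\HH$, as $u\frac{d}{du}(x\circ f)$ is a section of $\HH$. Near $u_\alpha$, the section $(u-u_\alpha)\frac{d\gamma}{du}$ lies in $\LL$. So $\LL'/\LL$ has length at most one at each of $u_1,\dots,u_s$, and vanishes elsewhere. Hence
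$$\operatorname{length}(\HH/\LL')\geq\lambda_+.$$

A tangent vector to $W$ gives a variation $\dot\gamma$ of $\gamma$. Near $u_\alpha$, the equation of $D_j$ pulls back to a unit times $(u-u_\alpha(p))^{m_{\alpha j}}$. Differentiating, we find that $\dot\gamma+\dot u_\alpha\frac{d\gamma}{du}$ lies in $\LL$ near $u_\alpha$. As $\dot u_0=0$, it follows that $\dot\gamma$ is a section of $\LL'$. By \eqref{EqLift}, $dx(\dot\gamma)=\dot p^+$. So the image of $TW$ in $P^+$ lies in the kernel of the map $P^+\to H^0(\HH/\LL')$.

The $\C[u]$-module $H^0(\HH/\LL')$ is generated by the images of the $n$ generators of $\HH$. So the images of the polynomial sections of degree $<i$ increase strictly with $i$ until they fill the module. Thus the above map has rank at least $\min(\lambda_+,\ell)$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmAge}}
By \eqref{EqLower} and Lemma \ref{LemUpper}, we have $\min(\lambda_+,\ell)+\min(\lambda_-,\ell)\leq L$. Both terms are non-negative and $\ell>L$, so $\lambda_++\lambda_-\leq L$. By \eqref{EqWeights} and \eqref{EqEll}, this reads
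$$A_X(\nu_+)+A_X(\nu_-)+\frac{e_++e_-}{N}-(n-n_0)\ \leq\ n_0+k+\frac{e_++e_-}{N}.$$
Hence $A_X(\nu_+)+A_X(\nu_-)\leq n+k$. \qed

\section{Consequences of the age inequality}

\subsection{The index-one cover}
Let $x\in X$ be a klt point of index $r$. After shrinking $X$, let $\pi:V\to X$ be the index-one cover \cite[Def.5.19]{KM98}. It is a cyclic quasi-\'etale cover of degree $r$, with $K_V$ Cartier and with a single point $v$ over $x$. Its Galois group acts faithfully on the fibre of $\omega_V$ at $v$. So every $\chi\in\frac1r\Z/\Z$ arises from a unique element $g_\chi$. The cover is \'etale wherever $K_X$ is Cartier. So for $\chi\neq0$, the set $\pi(\Fix(g_\chi))$ lies in the non-Gorenstein locus.

\begin{proof}[Proof of Theorem \ref{ThmIndex}]
For $\chi\neq0$ we have $\dim_v\Fix(g_\chi)\leq d$. Apply Theorem \ref{ThmAge} with $Z=\{v\}$. It gives numbers $A_\pm\geq\mld_x(X)$ with $A_\pm\equiv\pm\chi$ modulo $\Z$ and $A_++A_-\leq n+d$.

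Suppose $n+d=2m+1$, so that $\mld_x(X)>m$. Take $\chi=\frac1r$. Then $A_-\geq m+1-\frac1r$, and so $A_+\leq m+\frac1r$. Since $\mld_x(X)\in\frac1r\Z$, we get $\mld_x(X)=m+\frac1r$.

Suppose $n+d=2m$, so that $\mld_x(X)>m-\frac12$. Take $\chi=\lfloor r/2\rfloor/r$. One of $A_\pm$ is at most $m$. It is congruent to $\pm\chi$, so it is at most $m-\chi$. Hence $\chi<\frac12$, which means that $r$ is odd, and $m-\chi=m-\frac12+\frac1{2r}$. This is the only element of $\frac1r\Z$ in the interval $(m-\frac12,m-\chi]$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{CorIsolated} and \ref{CorTop}]
If $r=1$ then $\mld_x(X)$ is an integer, and it is at most $n$ by Theorem \ref{ThmAge} with $g=\mathrm{id}$, $Z=\{v\}$ and $k=n$. Corollary \ref{CorIsolated} now follows from Theorem \ref{ThmIndex} with $d=0$, and from Example \ref{ExSharp}.

Let $r>1$. By normality, $d\leq n-2$. Theorem \ref{ThmIndex} bounds $\mld_x(X)$ by $n-\frac32+\frac16$ if $d=n-2$, by $n-2+\frac1r$ if $d=n-3$, and by $n-2$ if $d\leq n-4$. This gives Corollary \ref{CorTop}(1). Canonical singularities are Gorenstein in codimension two. So in (2) we must have $d=n-3$, and Theorem \ref{ThmIndex} gives the stated value.
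\end{proof}

\subsection{Fourfolds}
\begin{proof}[Proof of Theorem \ref{ThmFourfold}]
For $1\leq j\leq\lfloor r/2\rfloor$, apply Theorem \ref{ThmAge} to $\chi=j/r$, with $Z=\Fix(g_\chi)$ and $k=0$. The numbers $A_X(\nu_\pm)$ are not integers and their sum is at most $4$. So one of them is less than $2$. Write that valuation as $m\cdot\ord_{E_j}$. The divisor $E_j$ is exceptional, so $A_X(E_j)>1$, which forces $m=1$. As $A_X(E_j)\equiv\pm j/r$, the divisors $E_j$ are distinct. Thus $\lfloor r/2\rfloor\leq\mathrm{difficulty}(X)$.

Now let $X$ be obtained from $Y$ as in the statement, and let $E$ be exceptional over $X$ with $A_X(E)<2$. Log discrepancies do not decrease along the program \cite[Lem.3.38]{KM98}, so $A_Y(E)<2$. Since $Y$ is smooth, $E$ is a divisor on $Y$. Exactly $\rho(Y)-\rho(X)$ divisors on $Y$ are contracted, so $\mathrm{difficulty}(X)\leq\rho(Y)-\rho(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorRing}]
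By \cite{BCHM}, some minimal model program of $Y$ ends with a model $X$ on which $K_X$ is nef and big. By Theorem \ref{ThmFourfold}, $(2\rho(Y)-1)!\,K_X$ is Cartier. Koll\'ar's effective base point free theorem \cite{Kol93} says the following: if $H$ is a nef Cartier divisor on a projective klt variety $X$ and $2H-K_X$ is nef and big, then a multiple of $H$ depending only on the dimension is base point free. So $|mK_X|$ is base point free for some $m$ depending only on $\rho(Y)$.

On the canonical model, $mK$ is then an ample and globally generated Cartier divisor. By Kawamata--Viehweg vanishing, $\OO(jK)$ has no higher cohomology there for $j\geq2$. So $\OO(jK)$ is $0$-regular with respect to $mK$ for $j\geq4m+2$. By Mumford's regularity theorem, $H^0(jK)\otimes H^0(mK)\to H^0((j+m)K)$ is surjective for these $j$. Hence the canonical ring is generated in degrees $\leq5m+1$.
\end{proof}

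\subsection{Purity}
\begin{proof}[Proof of Corollary \ref{CorPurity}]
Let $X'\to X$ be the cover, and let $x'$ be a point over $x$ where it is not \'etale. After shrinking $X$, let $V\to X$ be a Galois quasi-\'etale cover which dominates both $X'$ and the index-one cover. Then $K_V$ is Cartier. Write $X=V/G$ and $X'=V/H$. The map $X'\to X$ is \'etale at the image of $y\in V$ if and only if $G_y\subset H$.

Choose $v$ over $x'$, and $g\in G_v\setminus H$. Then $\Fix(g)$ maps into the branch locus. Theorem \ref{ThmAge} with $Z=\{v\}$ gives $2\mld_x(X)\leq n+\dim_v\Fix(g)$, which is the first claim.

The link of an isolated klt singularity of dimension $\geq2$ has finite fundamental group, by Braun \cite{Bra21}. If that group were non-trivial, it would define a quasi-\'etale cover of an \'etale neighbourhood of $x$, branched exactly at $x$. The first claim would then give $\mld_x(X)\leq\frac n2$.
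\end{proof}

\section{Explicit examples}

We write $\frac1r(k_1,\dots,k_n)$ for the quotient of $\C^n$ by $\Z/r$ acting with these weights. If the action is free outside the origin, the minimal log discrepancy is the least age of a non-trivial element, and the index is $r/\gcd(r,\sum k_i)$.

\begin{ex}[All values occur]\label{ExSharp}
For $c\geq1$, the singularity $\frac1r(1,-1,\dots,1,-1,1)$ of dimension $2c+1$ has index $r$ and $\mld=c+\frac1r$. For $r$ odd, the singularity $\frac1r(1,-1,\dots,1,-1,1,-2)$ of dimension $2c$ has index $r$. Its $j$-th element has age $c-\frac jr$ for $j<\frac r2$, and age greater than $c$ otherwise. So $\mld=c-\frac12+\frac1{2r}$.

Multiplying by $\C^d$ adds $d$ to the minimal log discrepancy, and realises every value in Theorem \ref{ThmIndex}. In particular $\frac13(1,1)\times\C^{n-2}$ has $\mld=n-\frac43$. The integer values in Corollary \ref{CorIsolated} come from cones over smooth hypersurfaces of degree $e\leq n$ in $\PP^n$, which have $\mld=n+1-e$.
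\end{ex}

\begin{ex}[The thresholds]
The isolated singularities $\frac13(1,1,1)$ and $\frac19(1,4,7)$ both have $\mld=1=\frac{n-1}{2}$, but their indices are $1$ and $3$. So at the threshold of Corollary \ref{CorIsolated} the value need not determine the index. The singularity $\frac12(1,\dots,1)$ has $\mld=\frac n2$ and link $\mathbb{RP}^{2n-1}$, so Corollary \ref{CorPurity} is sharp.
\end{ex}

\begin{ex}[Dimensions four and five]
The fourfold $Y=\PP_{\PP^3}(\OO\oplus\OO(3))$ has $\rho(Y)=2$. Contracting its negative section is a step of the minimal model program, and produces $\PP(1,1,1,1,3)$, which has a point of index $3=2\rho(Y)-1$. In dimension five, the terminal singularities $\frac1r(1,-1,1,-1,1)$ have difficulty zero and index $r$. So the first inequality of Theorem \ref{ThmFourfold} fails beyond dimension four.
\end{ex}

\begin{thebibliography}{BCHM}

\bibitem[AV02]{AV02} D.~Abramovich and A.~Vistoli, \emph{Compactifying the space of stable maps}, J. Amer. Math. Soc. 15 (2002).

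\bibitem[Ale93]{Ale93} V.~Alexeev, \emph{Two two-dimensional terminations}, Duke Math. J. 69 (1993).

\bibitem[Amb09]{Amb09} F.~Ambro, \emph{On the classification of toric singularities}, Contemp. Math. 502 (2009).

\bibitem[Art68]{Art68} M.~Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968).

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Bor97]{Bor97} A.~Borisov, \emph{Minimal discrepancies of toric singularities}, Manuscripta Math. 92 (1997).

\bibitem[Bra21]{Bra21} L.~Braun, \emph{The local fundamental group of a Kawamata log terminal singularity is finite}, Invent. Math. 226 (2021).

\bibitem[CZ14]{CZ14} P.~Cascini and D.-Q.~Zhang, \emph{Effective finite generation for adjoint rings}, Ann. Inst. Fourier 64 (2014).

\bibitem[CT26]{CT26} J.-C.~Chen and H.-H.~Tseng, \emph{Rational curves on Campana orbifolds}, arXiv:2611.15191.

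\bibitem[Dri02]{Dri02} V.~Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem[ELM04]{ELM04} L.~Ein, R.~Lazarsfeld and M.~Musta\c{t}\u{a}, \emph{Contact loci in arc spaces}, Compos. Math. 140 (2004).

\bibitem[EMY03]{EMY03} L.~Ein, M.~Musta\c{t}\u{a} and T.~Yasuda, \emph{Jet schemes, log discrepancies and inversion of adjunction}, Invent. Math. 153 (2003).

\bibitem[HLL]{HLL} J.~Han, J.~Liu and Y.~Luo, \emph{ACC for minimal log discrepancies of terminal threefolds}, arXiv:2202.05287.

\bibitem[JK13]{JK13} J.~Johnson and J.~Koll\'ar, \emph{Arc spaces of $cA$-type singularities}, J. Singul. 7 (2013).

\bibitem[Kwk15]{Kwk15} M.~Kawakita, \emph{The index of a threefold canonical singularity}, Amer. J. Math. 137 (2015).

\bibitem[Kaw92]{Kaw92} Y.~Kawamata, \emph{The minimal discrepancy coefficients of terminal singularities in dimension 3}, appendix to V.~V.~Shokurov, \emph{3-fold log flips}, Russian Acad. Sci. Izv. Math. 40 (1993).

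\bibitem[Kol93]{Kol93} J.~Koll\'ar, \emph{Effective base point freeness}, Math. Ann. 296 (1993).

\bibitem[Kol04]{Kol04} J.~Koll\'ar, \emph{Seifert $G_m$-bundles}, arXiv:math/0404386.

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[KN15]{KN15} J.~Koll\'ar and A.~N\'emethi, \emph{Holomorphic arcs on singularities}, Invent. Math. 200 (2015).

\bibitem[Lan26]{Lan26} A.~Landi, \emph{Minimal log discrepancies are lower semicontinuous and bounded}, arXiv:2611.30971.

\bibitem[LX20]{LX20} C.~Li and C.~Xu, \emph{Stability of valuations and Koll\'ar components}, J. Eur. Math. Soc. 22 (2020).

\bibitem[LZ25]{LZ25} C.~Li and Z.~Zhou, \emph{Minimal log discrepancy and orbifold curves}, preprint, 2025.

\bibitem[Liu26]{Liu26} J.~Liu, \emph{Lower semicontinuity of minimal log discrepancies}, preprint, December 2026.

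\bibitem[McL16]{McL16} M.~McLean, \emph{Reeb orbits and the minimal discrepancy of an isolated singularity}, Invent. Math. 204 (2016).

\bibitem[NS22a]{NS22} Y.~Nakamura and K.~Shibata, \emph{Inversion of adjunction for quotient singularities}, Algebr. Geom. 9 (2022).

\bibitem[NS22b]{NS-index} Y.~Nakamura and K.~Shibata, \emph{Shokurov's index conjecture for quotient singularities}, arXiv:2209.04845.

\bibitem[NS26]{NS26} Y.~Nakamura and K.~Shibata, \emph{A non-klt counterexample to Shokurov's index conjecture}, arXiv:2608.28038.

\bibitem[Rei87]{Rei87} M.~Reid, \emph{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. 46 (1987).

\bibitem[Sho88]{Sho88} V.~V.~Shokurov, \emph{Problems about Fano varieties}, in: Birational geometry of algebraic varieties, open problems, Katata, 1988.

\bibitem[Sho04]{Sho04} V.~V.~Shokurov, \emph{Letters of a bi-rationalist V. Minimal log discrepancies and termination of log flips}, Proc. Steklov Inst. Math. 246 (2004).

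\bibitem[Tou72]{Tou72} J.-C.~Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.

\bibitem[Xu14]{Xu14} C.~Xu, \emph{Finiteness of algebraic fundamental groups}, Compos. Math. 150 (2014).

\bibitem[Xu26]{Xu26} Z.~Xu, \emph{Free rational curves on singular Fano varieties}, arXiv:2611.30137.

\end{thebibliography}
\end{document}
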